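\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\E}{\mathcal{E}}

\begin{document}

\title{\Large\textbf{Intrinsic diameter estimates for convex boundaries under a lower Ricci curvature bound}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the induced metric on the convex boundary of a compact manifold with nonnegative Ricci curvature. We prove a Bonnet--Myers theorem for this metric, with a constant independent of the dimension, and we estimate the intrinsic diameter of each boundary component by the diameter of the manifold. No bound on the sectional curvature or on the volume is assumed.
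\end{abstract}

\section{Introduction}

Throughout, $(M^n,g)$, $n\ge3$, denotes a compact connected Riemannian manifold with nonempty smooth boundary $\Sigma$. We write $\nu$ for the outer unit normal, $\II(X,Y)=\langle\nabla_X\nu,Y\rangle$ for the second fundamental form and $H$ for its trace. The boundary is called convex if $\II\ge0$. The distance $d_\Sigma$, the balls $B_\Sigma(x,r)$ and the diameter of $\Sigma$ always refer to the \emph{induced} Riemannian metric, so that only curves lying in $\Sigma$ are allowed.

Let $K,\kappa\ge0$ be constants and put $\Theta=K+\kappa^2$. If $\sec\ge K$ and $\II\ge\kappa g$, then $\sec_\Sigma\ge\Theta$ by the Gauss equation. When $\Theta>0$, the Bonnet--Myers theorem gives
\begin{equation}\label{1.1}
\diam\Sigma\le\frac{\pi}{\sqrt{\Theta}}.
\end{equation}
The problem we consider is whether an estimate of this kind survives under the assumptions
\begin{equation}\label{1.2}
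\Ric\ge(n-1)Kg\quad\text{in }M,\qquad \II\ge\kappa g\quad\text{on }\Sigma .
\end{equation}
For a unit vector $e$ tangent to $\Sigma$, the Gauss equation now reads
\[
\Ric_\Sigma(e,e)=\Ric(e,e)-\sec(e,\nu)+H\,\II(e,e)-|\II(e,\cdot)|^2,
\]
and (\ref{1.2}) gives no upper bound for $\sec(e,\nu)$. In fact $\Sigma$ may carry no metric of positive Ricci curvature. For $n\ge4$ and $r_0>1$, the part $\{1\le r\le r_0\}$ of the Riemannian Schwarzschild manifold
\[
(1-r^{3-n})\,d\theta^2+(1-r^{3-n})^{-1}dr^2+r^2g_{S^{n-2}},\qquad \theta\in\mathbb R\big/\tfrac{4\pi}{n-3}\mathbb Z,
\]
is Ricci flat, and its boundary $S^1\times S^{n-2}$ is strictly convex.

Condition (\ref{1.2}) has a long history. On surfaces it bounds the length of the boundary, see Toponogov \cite{T} and Hang--Wang \cite{HW}. In higher dimensions the distance to the boundary is at most $1/\kappa$ \cite{K,L}. M.~Li \cite{L} conjectured that a complete manifold satisfying (\ref{1.2}) with $\kappa>0$ is compact. This was proved recently by Yan and Zhu \cite{YZ}, and a second proof by Fujitani \cite{F} bounds the diameter of $M$. A bound for $\diam M$, however, does not by itself control the length of curves confined to $\Sigma$.

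Less is known about the induced metric. The method of Choi and Wang \cite{CW} gives $\lambda_1(\Sigma)\ge(n-1)K/2$, and Xia \cite{X} proved $\lambda_1(\Sigma)\ge(n-1)\kappa^2$. Kolesnikov and Milman \cite{KM} unified and refined these estimates. They strengthened the spectral gap to a logarithmic Sobolev inequality in cases where $\Sigma$ itself has positive curvature, for instance when $\sec\ge0$ and $\kappa>0$. X.~Wang \cite{Wx} raised the problem of estimating the size of $\Sigma$ under (\ref{1.2}) and formulated conjectures on its area. To our knowledge, no bound for $\diam\Sigma$ in terms of $n$, $K$ and $\kappa$ has been available in any dimension $n\ge3$.

We show that (\ref{1.1}) remains true up to an absolute constant. To state the results, let $\mu$ and $\sigma$ be the volume measure of $M$ and the area measure of $\Sigma$, both normalized to have mass one. For $m=\mu$ or $\sigma$, and for a Lipschitz function $f$ with $\int f^2dm=1$, we set
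\[
\Ent_m(f^2)=\int f^2\log f^2\,dm,\qquad \E_m(f)=\int|\nabla f|^2dm .
\]
When $m=\sigma$ the gradient is that of $\Sigma$. The variance is denoted by $\Var_m$.

\begin{theorem}\label{T1}
Suppose that (\ref{1.2}) holds with $K,\kappa\ge0$ and $\Theta=K+\kappa^2>0$. Then $\Sigma$ is connected and
\[
\diam\Sigma\le\frac{100}{\sqrt{K+\kappa^2}} .
\]
Moreover, every Lipschitz function $f$ on $\Sigma$ with $\int f^2d\sigma=1$ satisfies
\begin{equation}\label{1.3}
\Ent_\sigma(f^2)\le 3n\log\Big(1+\frac{80\,\E_\sigma(f)}{n^2\Theta}\Big)+6\min\Big\{1,\frac{2\,\E_\sigma(f)}{(n-1)\Theta}\Big\}.
\end{equation}
\end{theorem}

If $\Theta=0$ there is no preferred scale, and we compare the boundary with the manifold instead.

\begin{theorem}\label{T2}
Suppose that $\Ric\ge0$ and $\II\ge0$, and let $D=\diam M$.

(a) Every component $\Sigma'$ of $\Sigma$ satisfies $\diam\Sigma'\le C(\log n)D$, where $C$ is an absolute constant.

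(b) For $x\in\Sigma$ and $0<r\le D$ we have $\sigma(B_\Sigma(x,r))\ge c\,(r/D)^{4n}$, where $c>0$ depends only on $n$.
\end{theorem}

\noindent\textit{Remark.} Geodesic balls in space forms give equality in (\ref{1.1}). Hence the diameter bound in Theorem \ref{T1} is optimal in every dimension, up to replacing $100$ by a number not smaller than $\pi$. We do not determine the best constant, and we do not know whether the factor $\log n$ in Theorem \ref{T2} is needed. By \cite{YZ}, when $\kappa>0$ it suffices in Theorem \ref{T1} to assume that $M$ is complete.

\medskip
Both theorems come from the following principle, which carries an entropy inequality from the interior to the boundary.

\begin{theorem}\label{T3}
Suppose that $\Ric\ge0$ and $\II\ge0$. Let $\Phi:[0,\infty)\to[0,\infty)$ be continuous, concave and nondecreasing, and assume that
\begin{equation}\label{1.4}
\Ent_\mu(w^2)\le\Phi(\E_\mu(w))
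\end{equation}
for all Lipschitz functions $w$ on $M$ with $\int w^2d\mu=1$. Then
\begin{equation}\label{1.5}
\Ent_\sigma(f^2)\le3\,\Phi(2\E_\sigma(f))+6\Var_\sigma(f)
\end{equation}
for all Lipschitz functions $f$ on $\Sigma$ with $\int f^2d\sigma=1$.
\end{theorem}

The constants in (\ref{1.5}) do not depend on the ratio $|\Sigma|/|M|$, which can be arbitrarily large. This is due to a reverse inequality of Heintze--Karcher type.

\begin{theorem}\label{T4}
Suppose that $\Ric\ge0$ and $\II\ge0$, and let $\rho$ be the distance to $\Sigma$. Then
\[
\frac{|\Sigma|}{|M|}\int_M\rho\,d\mu\le2 .
\]
\end{theorem}

Our method is to integrate Reilly's formula along the Dirichlet-to-Neumann semigroup. This expresses the Dirichlet energy of a function on $\Sigma$ through the Hessians of a family of harmonic functions $u_t$ on $M$, while its entropy is expressed through their gradients. We then apply (\ref{1.4}) to $|\nabla u_t|$. Reilly's formula was applied to a single harmonic extension in \cite{CW,X,E}, and combined with the comparison for $\Delta\rho$ in \cite{DK}; a trace inequality is applied to $|\nabla u|$ in \cite{YZ}. We obtain (\ref{1.4}) by the heat flow method of Bakry and \'Emery \cite{BE}, and we pass from entropy to diameter as Bakry and Ledoux \cite{BL} do. The proof of Theorem \ref{T4} uses the duality with the Neumann problem employed in \cite{KM}, followed by the moment iteration of Aida and Stroock \cite{AS}.

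The plan of the paper is the following. Section 2 collects the formulas we need, and Section 3 gives three applications. In Section 4 we deduce Theorems \ref{T1} and \ref{T2} from Theorem \ref{T3}. Section 5, which depends only on Section 2, contains the proofs of Theorems \ref{T3} and \ref{T4}.

\section{Preliminaries}

In this section (\ref{1.2}) holds with $K,\kappa\ge0$, and $\Theta=0$ is allowed. Integrals with no indicated measure are taken with respect to the unnormalized volume or area. For $u\in C^\infty(M)$ put
\[
Q(u)=\int_M\big(|\nabla^2u|^2+\Ric(\nabla u,\nabla u)\big)+\int_\Sigma\big(Hu_\nu^2+\II(\nabla^\Sigma u,\nabla^\Sigma u)\big).
\]
In particular $Q(u)\ge\int_M|\nabla^2u|^2$.

\begin{lemma}[\cite{R}]\label{L1}
For $u\in C^\infty(M)$ we have $Q(u)=\int_M(\Delta u)^2-2\int_\Sigma u_\nu\,\Delta_\Sigma u$.
\end{lemma}

For $x\in\Sigma$ let $\gamma_x(t)=\exp_x(-t\nu)$, and let $c(x)>0$ be the largest $t$ with $\rho(\gamma_x(t))=t$. Let $j_x(t)$ be the Jacobian of the normal exponential map for $0\le t<c(x)$, and set $j_x(t)=0$ for $t\ge c(x)$. The cut locus of $\Sigma$ has measure zero, so
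\begin{equation}\label{2.1}
\int_MF=\int_\Sigma\int_0^{c(x)}F(\gamma_x(t))\,j_x(t)\,dt\,dx .
\end{equation}
We have $j_x(0)=1$, and the Heintze--Karcher comparison \cite{HK,K} gives
\begin{equation}\label{2.2}
\kappa\,c(x)\le1,\qquad \frac{j_x'(t)}{j_x(t)}\le-\frac{(n-1)\kappa}{1-\kappa t}\le0\quad\text{for }0\le t<c(x).
\end{equation}

\begin{lemma}\label{L2}
Let $v\in C^\infty(M)$ be nonnegative. Then

(a) $n\kappa\int_Mv\le\int_\Sigma v+\int_M|\nabla v|$;

(b) if $\Delta v\ge0$, then $\eta\int_Mv\,(1+\eta\rho)^{-2}\le\int_\Sigma v$ for every $\eta>0$.
\end{lemma}

\begin{proof}
Fix $x$, and write $v(t)=v(\gamma_x(t))$, $j=j_x$ and $c=c(x)$. By (\ref{2.2}), $((1-\kappa t)j)'\le-n\kappa j$. We multiply by $v$, integrate by parts and discard the term at $t=c$, which has a favorable sign. This gives
\[
n\kappa\int_0^cvj\,dt\le v(0)+\int_0^c|v'|\,j\,dt ,
\]
and (a) follows from (\ref{2.1}). Similarly, since $j'\le0$,
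\[
\eta\int_0^c\frac{vj}{(1+\eta t)^2}\,dt\le v(0)+\int_0^c\frac{v'j}{1+\eta t}\,dt .
\]
The function $\psi=\log(1+\eta\rho)$ is nonnegative, Lipschitz and zero on $\Sigma$. The integral over $\Sigma$ of the last term is therefore
\[
\eta^{-1}\int_M\langle\nabla\psi,\nabla v\rangle=-\eta^{-1}\int_M\psi\Delta v\le0 .
\]
This proves (b).
\end{proof}

Next we recall two facts about the Neumann heat semigroup $P_t$. Let $w>0$ be smooth with $\int w^2d\mu=1$. Put $p=p_t=P_t(w^2)$ and $\phi=\log p$, and define
\[
I=\int_Mp\,|\nabla\phi|^2d\mu,\qquad J=\int_Mp\,|\nabla^2\phi|^2d\mu,\qquad B=\frac1{|M|}\int_\Sigma p\,|\nabla\phi|^2 .
\]
As $t\to0$, $p_t\to w^2$ uniformly and in $H^1$. Hence $I$ is continuous at $0$, with $I(0)=4\E_\mu(w)$. Also $\frac{d}{dt}\int p\log p\,d\mu=-I$, and $p_t\to1$ uniformly as $t\to\infty$.

\begin{lemma}[\cite{BE,Wf}]\label{L3}
For $t>0$ we have

(a) $-I'\ge2J+2(n-1)KI+2\kappa B$ and $J\ge I^2/n$;

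(b) $\int p_t\log p_t\,d\mu\le D^2/(4t)$, where $D=\diam M$.
\end{lemma}

\begin{proof}
We have $\partial_t\phi=\Delta\phi+|\nabla\phi|^2$ in $M$. On $\Sigma$, $\phi_\nu=0$ and hence $\partial_\nu|\nabla\phi|^2=-2\II(\nabla\phi,\nabla\phi)$. Bochner's formula and integration by parts give
\[
I'=-2\int_Mp\big(|\nabla^2\phi|^2+\Ric(\nabla\phi,\nabla\phi)\big)d\mu-\frac2{|M|}\int_\Sigma p\,\II(\nabla\phi,\nabla\phi).
\]
Moreover $nJ\ge\int p(\Delta\phi)^2d\mu\ge\big(\int p\,\Delta\phi\,d\mu\big)^2=I^2$. This is (a).

When $\Ric\ge0$ and $\II\ge0$, F.-Y.~Wang \cite{Wf} proved the log-Harnack inequality
\[
P_t(\log h)(x)\le\log P_th(y)+\frac{d(x,y)^2}{4t}
\]
for positive continuous $h$. Take $h=p_t$ and integrate against $w^2(x)\,d\mu(x)\,d\mu(y)$. By the symmetry of $P_t$, the left side becomes $\int p_t\log p_t\,d\mu$. By Jensen's inequality, $\int\log p_{2t}\,d\mu\le0$. This gives (b).
\end{proof}

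Let $\Lambda$ be the Dirichlet-to-Neumann operator: $\Lambda f=u_\nu$, where $u$ is the harmonic extension of $f$. It is a nonnegative self-adjoint elliptic pseudodifferential operator of order one \cite[Chapter 7]{Ta}. Its kernel consists of the constants, because $M$ is connected. Thus for $f\in C^\infty(\Sigma)$ the function $f_t=e^{-t\Lambda}f$ is smooth on $[0,\infty)\times\Sigma$, and it converges in $C^\infty$ to $\bar f=\int f\,d\sigma$. Let $u_t$ be the harmonic extension of $f_t$. At a minimum point of $f_t$ we have $\Lambda f_t\le0$, and the reverse holds at a maximum point. It follows that $\min f\le u_t\le\max f$.

\begin{lemma}\label{L4}
Let $f\in C^\infty(\Sigma)$, and let $G$ be a smooth function on $[\min f,\max f]$. Then
\begin{align}
\int_\Sigma\big(G(f)-G(\bar f)\big)&=\int_0^\infty\!\!\int_MG''(u_t)\,|\nabla u_t|^2\,dt,\label{2.3}\\
\int_\Sigma|\nabla f|^2&=\int_0^\infty Q(u_t)\,dt .\label{2.4}
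\end{align}
\end{lemma}

\begin{proof}
By Green's formula,
\[
\frac{d}{dt}\int_\Sigma G(f_t)=-\int_\Sigma G'(u_t)\,\partial_\nu u_t=-\int_MG''(u_t)|\nabla u_t|^2 .
\]
By Lemma \ref{L1},
\[
\frac{d}{dt}\int_\Sigma|\nabla f_t|^2=2\int_\Sigma\partial_\nu u_t\,\Delta_\Sigma f_t=-Q(u_t).
\]
Integrate both identities over $(0,\infty)$.
\end{proof}

The last lemma is Herbst's argument, as used in \cite{BL}.

\begin{lemma}\label{L5}
Suppose that $\Ent_\sigma(f^2)\le\Psi(\E_\sigma(f))$ for all Lipschitz $f$ with $\int f^2d\sigma=1$, where $\Psi$ is nondecreasing. Put $T(s)=\int_s^\infty\Psi(y^2/4)\,y^{-2}dy$. If $\varphi$ is Lipschitz on $\Sigma$ and $|\nabla\varphi|\le1$, then
\[
\max\varphi\le\frac1s\log\int e^{s\varphi}d\sigma+T(s)\qquad\text{for all }s>0 .
\]
\end{lemma}

\begin{proof}
Let $Z(y)=\int e^{y\varphi}d\sigma$ and $f=e^{y\varphi/2}Z(y)^{-1/2}$. Then $\E_\sigma(f)\le y^2/4$ and $\Ent_\sigma(f^2)=y^2\,(y^{-1}\log Z)'$. Integrate the hypothesis from $s$ to $\infty$, noting that $y^{-1}\log Z(y)\to\max\varphi$ as $y\to\infty$.
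\end{proof}

\section{Applications}

Toponogov \cite{T} proved that a simple closed geodesic on a closed surface of curvature at least one has length at most $2\pi$. Theorem \ref{T1} gives a counterpart in higher dimensions.

\begin{theorem}\label{T5}
Let $N^n$, $n\ge3$, be a closed manifold with $\Ric\ge n-1$. Every closed connected embedded totally geodesic hypersurface $S\subset N$ has intrinsic diameter at most $100$.
\end{theorem}

\begin{proof}
Cut $N$ along $S$, and let $M$ be a component of the result with nonempty boundary. Then $M$ satisfies (\ref{1.2}) with $K=1$ and $\kappa=0$. By Theorem \ref{T1}, $\partial M$ is connected and has diameter at most $100$. It is a Riemannian covering of $S$, so the same bound holds for $S$.
\end{proof}

The next result is a precompactness theorem for the boundaries.

\begin{theorem}\label{T6}
Fix $n\ge3$ and $D_0>0$. The boundary components of all $n$-manifolds with $\Ric\ge0$, $\II\ge0$ and $\diam M\le D_0$, equipped with their intrinsic distances, form a precompact class in the Gromov--Hausdorff topology.
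\end{theorem}

\begin{proof}
The diameters are uniformly bounded by Theorem \ref{T2}(a). By Theorem \ref{T2}(b), an $\varepsilon$-separated subset has at most $c^{-1}\max\{1,2D_0/\varepsilon\}^{4n}$ points. Gromov's criterion now applies.
\end{proof}

Finally, the logarithmic Sobolev inequality of \cite{KM} holds, up to an absolute constant, without any assumption on the sectional curvature.

\begin{theorem}\label{T7}
Under the assumptions of Theorem \ref{T1}, every Lipschitz function $f$ on $\Sigma$ with $\int f^2d\sigma=1$ satisfies
\[
\Ent_\sigma(f^2)\le\frac{260}{n(K+\kappa^2)}\int_\Sigma|\nabla f|^2d\sigma .
\]
\end{theorem}

\begin{proof}
Use $\log(1+y)\le y$ and $12/(n-1)\le18/n$ in (\ref{1.3}).
\end{proof}

\section{Proof of Theorems 1 and 2}

In each case we find a function $\Phi$ for which (\ref{1.4}) holds, and then apply Theorem \ref{T3} and Lemma \ref{L5}. It is enough to check (\ref{1.4}) for smooth positive $w$, since $|w|$ can be approximated by such functions uniformly and in $H^1$. We begin with Theorem \ref{T2}.

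\medskip
\noindent\textit{Proof of Theorem \ref{T2}.}
Rescale so that $D=1$. Lemma \ref{L3}(a) gives $I'\le-2I^2/n$, so that $I(t)\le I(0)/(1+2tI(0)/n)$. Together with Lemma \ref{L3}(b), this yields
\[
\Ent_\mu(w^2)=\int_0^tI+\int p_t\log p_t\,d\mu\le\frac n2\log\Big(1+\frac{8t\,\E_\mu(w)}n\Big)+\frac1{4t}
\]
for every $t>0$. Hence (\ref{1.4}) holds with
\[
\Phi(z)=\inf_{t>0}\Big\{\frac n2\log\Big(1+\frac{8tz}n\Big)+\frac1{4t}\Big\}.
\]
This function is concave and nondecreasing. It satisfies $0\le\Phi(z)\le\inf_t(4tz+\frac1{4t})=2\sqrt z$, so it is continuous on $[0,\infty)$.

By Theorem \ref{T3}, Lemma \ref{L5} applies with $\Psi(z)=3\Phi(2z)+6$. The bound $\Phi(z)\le2\sqrt z$ and the choice $t=1/n$ give
\begin{equation}\label{4.1}
\Psi(y^2/4)\le6+\min\Big\{5y,\ \frac{3n}2\log\Big(1+\frac{4y^2}{n^2}\Big)+\frac{3n}4\Big\}.
\end{equation}
Fix $x\in\Sigma$ and $r>0$. Take $\varphi=-\min\{d_\Sigma(x,\cdot),r\}$, with $\varphi=-r$ on the components not containing $x$. Since $\max\varphi=0$, Lemma \ref{L5} gives
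\begin{equation}\label{4.2}
\sigma(B_\Sigma(x,r))\ge e^{-sT(s)}-e^{-sr}\qquad\text{for all }s>0 .
\end{equation}

\noindent\textit{(1) Part (a).}
We shall use the identity
\begin{equation}\label{4.3}
\int_0^\infty\frac{\log(1+a^2y^2)}{y^2}\,dy=\pi a\qquad(a>0).
\end{equation}
For $s\le n$, we use the first bound in (\ref{4.1}) on $[s,n]$ and the second on $[n,\infty)$, and obtain
\[
T(s)\le\frac6s+5\log\frac ns+3\pi+\frac34 .
\]
Choose $s=1/\log n<1$. Then $\log(n/s)\le2\log n$, and so $sT(s)\le27$. With $r=28\log n$, (\ref{4.2}) becomes
\[
\sigma(B_\Sigma(x,r))\ge c_0:=e^{-27}-e^{-28}\qquad\text{for every }x\in\Sigma .
\]
Let $L=\diam\Sigma'$. On a minimizing geodesic of length $L$ in $\Sigma'$ we can center more than $L/(2r)$ disjoint open balls of radius $r$. Hence $L\le2r/c_0$, which is (a).

\medskip
\noindent\textit{(2) Part (b).}
For $y\ge1$, (\ref{4.1}) gives $\Psi(y^2/4)\le3n\log y+C(n)$. Therefore $e^{-sT(s)}\ge c_1s^{-3n}$ for $s\ge1$, with $c_1=c_1(n)>0$. Choose $A=A(n)\ge1$ so large that $e^{-s^{1/4}}\le\frac12c_1s^{-3n}$ for all $s\ge A$.

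Given $0<r\le1$, take $s=Ar^{-4/3}$. Then $s\ge A$ and $sr=A^{3/4}s^{1/4}\ge s^{1/4}$. By (\ref{4.2}),
\[
\sigma(B_\Sigma(x,r))\ge\tfrac12c_1s^{-3n}=\tfrac12c_1A^{-3n}r^{4n}.
\]
This is (b). \hfill$\Box$

\medskip
\noindent\textit{Proof of Theorem \ref{T1}.}

\noindent\textit{Step 1.} We claim that (\ref{1.4}) holds with
\begin{equation}\label{4.4}
\Phi(z)=n\log\Big(1+\frac{40z}{n^2\Theta}\Big).
\end{equation}
The point is to convert the boundary term $B$ in Lemma \ref{L3} into an interior term. We need the following quartic estimate, of a kind familiar from \cite{Wi}.

\begin{lemma}\label{L6}
In the notation of Lemma \ref{L3}, $\int p\,|\nabla\phi|^4d\mu\le(n+8)J$ for $t>0$.
\end{lemma}

\begin{proof}
The vector field $p|\nabla\phi|^2\nabla\phi$ is tangent to $\Sigma$, so its divergence has integral zero. That is,
\[
\int p\,|\nabla\phi|^4d\mu=-\int p\,\big\langle\nabla^2\phi,\ |\nabla\phi|^2g+2\,d\phi\otimes d\phi\big\rangle\,d\mu .
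\]
The second tensor in the inner product has norm $\sqrt{n+8}\,|\nabla\phi|^2$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

Apply Lemma \ref{L2}(a) to $v=p|\nabla\phi|^2$. By Lemma \ref{L6} and the Cauchy--Schwarz inequality,
\[
n\kappa I\le B+\int p\,\big(|\nabla\phi|^3+2|\nabla\phi||\nabla^2\phi|\big)d\mu\le B+\big(\sqrt{n+8}+2\big)\sqrt{IJ}.
\]
For $n\ge3$ we have $(\sqrt{n+8}+2)^2\le10n$. Multiplying by $\kappa$, we get
\[
n\kappa^2I\le\kappa B+\tfrac12n\kappa^2I+5J,
\]
and hence $\frac1{10}n\kappa^2I\le J+2\kappa B$. Lemma \ref{L3}(a) now gives
\[
-I'\ge J+\frac{n\kappa^2}{10}I+2(n-1)KI\ge\frac In\Big(I+\frac{n^2\Theta}{10}\Big).
\]
In other words, $I\le-n\frac{d}{dt}\log(I+n^2\Theta/10)$. Therefore
\[
\Ent_\mu(w^2)=\int_0^\infty I\,dt\le n\log\Big(1+\frac{10\,I(0)}{n^2\Theta}\Big).
\]
Since $I(0)=4\E_\mu(w)$, the claim follows.

\medskip
\noindent\textit{Step 2.} We bound the variance. The sharper eigenvalue estimates of \cite{X,KM} could be quoted here, but Lemma \ref{L4} gives what we need directly. For $u\in C^\infty(M)$, Lemma \ref{L2}(a) with $v=|\nabla u|^2$ yields
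\[
n\kappa^2\int_M|\nabla u|^2\le\kappa\int_\Sigma|\nabla u|^2+\kappa^2\int_M|\nabla u|^2+\int_M|\nabla^2u|^2 .
\]
Since $H\ge\kappa$ and $\II\ge\kappa g$, it follows that $Q(u)\ge(n-1)\Theta\int_M|\nabla u|^2$. Combining (\ref{2.4}) with (\ref{2.3}) for $G(y)=y^2$, we obtain
\begin{equation}\label{4.5}
\Var_\sigma(f)\le\frac{2}{(n-1)\Theta}\int_\Sigma|\nabla f|^2d\sigma
\end{equation}
for smooth $f$, and by approximation for Lipschitz $f$. In particular every locally constant function is constant, so $\Sigma$ is connected. If $\int f^2d\sigma=1$, then also $\Var_\sigma(f)\le1$. Thus Theorem \ref{T3}, (\ref{4.4}) and (\ref{4.5}) give (\ref{1.3}).

\medskip
\noindent\textit{Step 3.} By (\ref{1.3}) and $n\ge3$, Lemma \ref{L5} applies with
\[
\Psi(z)=3n\log\Big(1+\frac{80z}{n^2\Theta}\Big)+6\min\Big\{1,\frac z\Theta\Big\}.
\]
Letting $s\to0$ there, we find $\max\varphi-\int\varphi\,d\sigma\le T(0)$. We apply this to $\varphi=\pm d_\Sigma(x,\cdot)$ and add the two inequalities. Using (\ref{4.3}), we conclude that
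\[
\diam\Sigma\le2T(0)=\int_0^\infty\frac{\Psi(y^2)}{y^2}\,dy=\frac{3\pi\sqrt{80}+12}{\sqrt\Theta}<\frac{100}{\sqrt\Theta}.
\]
This completes the proof. \hfill$\Box$

\section{Proof of Theorems 3 and 4}

In this section $\Ric\ge0$, $\II\ge0$ and $\eta=|\Sigma|/|M|$. Theorem \ref{T4} is used in the proof of Theorem \ref{T3}, so we take it first.

\medskip
\noindent\textit{Proof of Theorem \ref{T4}.}

\noindent\textit{Step 1.} We write the volume as a mixture of uniform measures on normal segments, as in Khinchin's representation of a monotone density. By (\ref{2.2}), $j_x$ is nonincreasing, and it is right continuous. So there is a probability measure $m_x$ on $(0,c(x)]$ with $j_x(t)=m_x((t,\infty))$. Formula (\ref{2.1}) becomes
\begin{equation}\label{5.1}
\int_MF=\int_\Sigma\int\int_0^\tau F(\gamma_x(t))\,dt\,dm_x(\tau)\,dx .
\end{equation}
Define a measure $P$ on $(0,\infty)$ by
\[
\int h\,dP=\frac1{|M|}\int_\Sigma\int\tau\,h(\tau)\,dm_x(\tau)\,dx .
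\]
It has bounded support. By (\ref{5.1}), every continuous function $\chi$ on $[0,\infty)$ satisfies
\begin{equation}\label{5.2}
\int_M\chi(\rho)\,d\mu=\int\Big(\frac1\tau\int_0^\tau\chi(t)\,dt\Big)dP(\tau).
\end{equation}
In particular $P$ is a probability measure, and
\begin{equation}\label{5.3}
\int\tau^{-1}dP=\eta,\qquad\int\tau\,dP=2\int_M\rho\,d\mu .
\end{equation}
The convexity of $\Sigma$ enters through the next lemma.

\begin{lemma}\label{L7}
For every $F\in C^\infty([0,\infty))$ we have $\Var_P(F)\le\int\big(\tau F'(\tau)\big)^2dP$.
\end{lemma}

\begin{proof}
Let $\chi(t)=(tF(t))'$, so that $F(\tau)$ is the mean of $\chi$ on $[0,\tau]$. Given $h\in C^\infty(M)$ with $\int h\,d\mu=0$, solve
\[
\Delta w=h\ \text{ in }M,\qquad w_\nu=0\ \text{ on }\Sigma .
\]
Lemma \ref{L1} gives $\int_M|\nabla^2w|^2\le Q(w)=\int_Mh^2$.

Put $w_x(t)=w(\gamma_x(t))$. Then $w_x'(0)=0$ by the Neumann condition, and $|w_x''|\le|\nabla^2w|$ because $\gamma_x$ is a geodesic. Hence
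\[
\int_0^\tau\chi'(t)\,w_x'(t)\,dt=\int_0^\tau\big(\chi(\tau)-\chi(t)\big)w_x''(t)\,dt .
\]
By Green's formula, $\int_M\chi(\rho)h=-\int_M\chi'(\rho)\langle\nabla\rho,\nabla w\rangle$. We use (\ref{5.1}), the last identity and the Cauchy--Schwarz inequality, and obtain
\[
\Big(\int_M\chi(\rho)h\,d\mu\Big)^2\le\int_Mh^2d\mu\cdot\int\frac1\tau\int_0^\tau\big(\chi(\tau)-\chi(t)\big)^2dt\,dP(\tau).
\]
Taking the supremum over $h$ gives
\begin{equation}\label{5.4}
\Var_\mu(\chi(\rho))\le\int\frac1\tau\int_0^\tau\big(\chi(\tau)-\chi(t)\big)^2dt\,dP(\tau).
\end{equation}
Let $S(\tau)=\frac1\tau\int_0^\tau(\chi(t)-F(\tau))^2dt$. By (\ref{5.2}), the left side of (\ref{5.4}) equals $\int S\,dP+\Var_P(F)$. The right side equals $\int S\,dP+\int(\chi-F)^2dP$. Since $\chi-F=\tau F'$, the lemma follows.
\end{proof}

\noindent\textit{Step 2.} Put $N(q)=\int\tau^qdP$, which is finite for $|q|\le1$ by (\ref{5.3}). Let $|q|\le\frac12$ and $F=(\tau+\varepsilon)^q$. Then $|\tau F'|\le|q|F$. Applying Lemma \ref{L7} and letting $\varepsilon\to0$, we get
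\[
(1-q^2)\,N(2q)\le N(q)^2 .
\]
We iterate this inequality, starting from $2q=\pm1$. Since
\[
\prod_{i\ge0}\big(1-4^{-i-1}\big)^{2^i}\ge1-\sum_{i\ge0}2^i4^{-i-1}=\frac12 ,
\]
we find $N(\pm1)\le2\,N(\pm2^{-l})^{2^l}$ for every $l\ge1$. As $l\to\infty$, the right side tends to $2\exp(\pm\int\log\tau\,dP)$. Therefore $N(1)N(-1)\le4$. By (\ref{5.3}), this is the assertion. \hfill$\Box$

\medskip
\noindent\textit{Proof of Theorem \ref{T3}.}

\noindent\textit{Step 1.} We first show that every harmonic function $u\in C^\infty(M)$ satisfies
\begin{equation}\label{5.5}
\int_M|u|^{2/3}d\mu\le\Big(9\int_\Sigma u^2d\sigma\Big)^{1/3}.
\end{equation}
Lemma \ref{L2}(b), with $v=u^2$ and $\eta=|\Sigma|/|M|$, reads
\[
\int_Mu^2(1+\eta\rho)^{-2}d\mu\le\int_\Sigma u^2d\sigma .
\]
Theorem \ref{T4} gives $\int_M(1+\eta\rho)\,d\mu\le3$. By H\"older's inequality,
\[
\int_M|u|^{2/3}d\mu\le\Big(\int_M\frac{u^2}{(1+\eta\rho)^2}\,d\mu\Big)^{1/3}\Big(\int_M(1+\eta\rho)\,d\mu\Big)^{2/3},
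\]
and (\ref{5.5}) follows.

\medskip
\noindent\textit{Step 2.} Replacing $f$ by $|f|$ does not increase the variance and leaves the other terms of (\ref{1.5}) unchanged. By approximation we may thus assume that $f$ is smooth and positive, with $\int f^2d\sigma=1$. We may also assume that $f$ is not constant. Then no $u_t$ is constant, because $e^{-t\Lambda}$ is injective and fixes the constants. Put
\[
\alpha(t)=\frac2{|\Sigma|}\int_M|\nabla u_t|^2>0,\qquad\beta(t)=\frac2{|\Sigma|}\int_M|\nabla^2u_t|^2,\qquad V=\Var_\sigma(f)\in(0,1].
\]
By (\ref{2.3}) with $G(y)=y^2$, and by (\ref{2.4}),
\begin{equation}\label{5.6}
\int_0^\infty\alpha\,dt=V,\qquad\int_0^\infty\beta\,dt\le2\E_\sigma(f).
\end{equation}

Now take $G(y)=y^2\log y^2$ in (\ref{2.3}). Here $G''(y)=2\log y^2+6$, and $G(\bar f)\le0$ because $0<\bar f\le1$. In terms of the Lipschitz functions $w_t=|\nabla u_t|/\|\nabla u_t\|_{L^2(\mu)}$, we obtain
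\begin{equation}\label{5.7}
\Ent_\sigma(f^2)\le\int_0^\infty\alpha(t)\Big(\int_Mw_t^2\log u_t^2\,d\mu+3\Big)dt .
\end{equation}
Jensen's inequality gives
\[
\int_Mw_t^2\log u_t^{2/3}\,d\mu\le\Ent_\mu(w_t^2)+\log\int_Mu_t^{2/3}d\mu .
\]
Since $|\nabla|\nabla u_t||\le|\nabla^2u_t|$ almost everywhere, we have $\E_\mu(w_t)\le\beta/\alpha$. So the first term on the right is at most $\Phi(\beta/\alpha)$, by (\ref{1.4}). Since $\int f_t^2d\sigma\le1$, the second term is at most $\frac13\log9$, by (\ref{5.5}). Substituting in (\ref{5.7}), we get
\[
\Ent_\sigma(f^2)\le3\int_0^\infty\alpha\,\Phi(\beta/\alpha)\,dt+(3+\log9)\,V .
\]
Finally, we apply Jensen's inequality to the probability measure $\alpha\,dt/V$ and use (\ref{5.6}):
\[
\int_0^\infty\alpha\,\Phi(\beta/\alpha)\,dt\le V\,\Phi\Big(\frac{2\E_\sigma(f)}V\Big)\le\Phi(2\E_\sigma(f)).
\]
The last inequality holds because $\Phi$ is concave, $\Phi(0)\ge0$ and $V\le1$. As $3+\log9<6$, this proves (\ref{1.5}). \hfill$\Box$

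\end{document}
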